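# Exploring temporal graphs of bounded degree in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every always-connected temporal graph with $n$ vertices and average temporal maximum degree $D$ can be explored in $O(Dn\log^3(2n/D))$ steps. The best previous bound was $O(n^{3/2}\sqrt{D\log n})$. In particular, $O(n\log^3 n)$ steps suffice if the snapshots have bounded degree, if the underlying graph is planar or has bounded treewidth, or if two moves per step are allowed. We also construct temporal graphs whose snapshots are paths and which require $\Omega(n\log^2 n)$ steps, improving the lower bound $\Omega(n\log n)$. This determines the worst-case exploration time for snapshots of bounded degree up to one factor of $\log n$.

## 1. Introduction

A *temporal graph* $G=(G_t)_{t\ge1}$ is a sequence of graphs, called *snapshots*, on a common set $V$ of $n\ge2$ vertices. Its *underlying graph* is the union of the snapshots. It is *always-connected* if every snapshot is connected.

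A *temporal walk* is a sequence of vertices $W_0,W_1,\dots$ such that, at each step $t$, either $W_t=W_{t-1}$ or $W_{t-1}W_t\in E(G_t)$. Walks during any other interval of steps are defined in the same way. Let $\mathrm T_{\rm EXP}(G)$ be the least $T$ such that, from every starting vertex, some temporal walk visits all vertices within $T$ steps.

An always-connected temporal graph satisfies $\mathrm T_{\rm EXP}(G)\le n^2$ (see Lemma 4), so only its first $n^2$ snapshots matter. A sequence of $n^2$ snapshots may therefore be extended by repeating the last one.

Following [4], put
$$d_{\max}(v)=\max_t\deg_{G_t}(v),\qquad D=\frac1n\sum_{v\in V}d_{\max}(v).$$
The number $D$ is the *average temporal maximum degree*. It is at most the largest degree in any snapshot, and at most the average degree of the underlying graph.

### Previous results

Michail and Spirakis [10] introduced the exploration problem. Erlebach, Hoffmann and Kammer [6] showed that always-connected temporal graphs can require $\Omega(n^2)$ steps.

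For snapshots of bounded degree, Erlebach and Spooner [8] proved the upper bound $O(n^2/\log n)$. Erlebach, Kammer, Luo, Sajenko and Spooner [7] improved it to $O(n^{7/4})$. The best known bound is
$$\mathrm T_{\rm EXP}(G)=O\big(n^{3/2}\sqrt{D\log n}\big),$$
due to Bastide, Groenland, Michel, Rambaud and Smolarova [4]. It also gives the best known bound for planar underlying graphs.

Better bounds are known under additional hypotheses:

- Adamson and Spirakis [1] obtained $O(w^{9/2}n^{4/3}\log^{5/2}n)$ when the underlying graph has treewidth $w$.
- Kammer, Kiefer and Meintrup [9] obtained near-linear bounds for temporal graphs that are highly regular in the sense of Weisfeiler–Leman colourings.
- For independent, identically distributed random snapshots, the expected exploration time is $O(Dn\log^3n)$ [4].

The best known lower bound for constant degree is $\Omega(n\log n)$ [6]. For maximum degree $\Delta$ at least an absolute constant, Carnevale [5] proved the lower bound $\Omega(\Delta n\log(2n/\Delta))$, even when $\Delta$ bounds the degree of the underlying graph. He names closing the polynomial gap between the upper and lower bounds as the main question, open even for constant degree.

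### New results

**Theorem 1.** *Let $G$ be an always-connected temporal graph with $n\ge2$ vertices and average temporal maximum degree $D$. For every integer $d$ with $D\le d\le n-1$,*
$$\mathrm T_{\rm EXP}(G)\le 37\,dn\,\lceil\log_2(n/d)\rceil^3 .$$
*An exploration within this bound can be found in deterministic polynomial time.*

By Carnevale's lower bound, Theorem 1 is optimal up to a factor $O(\log^2(2n/d))$. It also shows that the bound $O(Dn\log^3n)$ for random snapshots holds without any randomness.

Our second theorem shows that the exponent $3$ cannot be lowered below $2$.

**Theorem 2.** *There is an absolute constant $c>0$ such that the following holds for all sufficiently large $n$ and all integers $2\le\Delta\le n^c$. There is an $n$-vertex temporal graph, whose snapshots are spanning trees of maximum degree at most $\Delta$, in which every exploration from every starting vertex takes at least*
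$$c\,\Delta n\,\frac{\log^2n}{\log\Delta}$$
*steps.*

This improves the previous lower bounds for snapshots of degree at most $\Delta$ whenever $\Delta=n^{o(1)}$.

**Corollary 3.** *The following hold for always-connected temporal graphs on $n$ vertices.*

1. *For each fixed $\Delta\ge2$, the worst-case exploration time for snapshots of maximum degree at most $\Delta$ is $\Omega(n\log^2n)$ and $O(n\log^3n)$.*
2. *If the underlying graph has $m$ edges, then $O(m\log^3n)$ steps suffice. This gives $O(n\log^3n)$ for planar graphs and for every proper minor-closed class, and $O(wn\log^3n)$ for treewidth $w$.*
3. *If $D=o(n)$, then $o(n^2)$ steps suffice.*
4. *With two moves per step and no degree restriction, the worst-case exploration time is $\Omega(n\log^2n)$ and $O(n\log^3n)$.*

### Methods and credit

The main new ingredient for Theorem 1 is Lemma 6. It says that if all snapshots are paths, then the reachability relation over any $8g$ steps contains $g$ disjoint perfect matchings. Its proof applies the "recording" argument of [4] to an obstruction given by Hall's theorem.

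These matchings give doubly stochastic transition matrices with small entries. We combine the matrices along a binary hierarchy of time scales and count collisions. Kammer, Kiefer and Meintrup [9] use such a scheme, together with its derandomisation, inside one Weisfeiler–Leman colour class, where regularity supplies the matrices. Lemmas 5 and 6 remove the need for regularity.

The proof of Theorem 2 uses Carnevale's rotating-cycle gadget [5], which derives from the rotating star of [6]. It also uses his idea of reassigning target vertices so that one of them is always missed. We do this at many scales at once. The additional logarithm comes from a game inspired by the hunter-and-rabbit game of [2, 3].

All proofs are given in full.

## 2. Two elementary lemmas

The first lemma is standard [6, 10].

**Lemma 4.** *In an always-connected temporal graph on $n$ vertices, every vertex can reach every other vertex during any interval of $n-1$ steps.*

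*Proof.* Until the set of reachable vertices is all of $V$, each snapshot has an edge leaving it. So this set grows at every step. ∎

The second lemma lets us replace all snapshots by paths.

**Lemma 5.** *Let $G$ be always-connected. For each $v\in V$, let $U_v$ be a set with $|U_v|\ge d_{\max}(v)$. Let $U$ be the disjoint union of these sets, and let $\pi:U\to V$ send $U_v$ to $v$. Then there is a temporal graph $P$ on $U$, whose snapshots are spanning paths, such that $\pi$ maps temporal walks in $P$ to temporal walks in $G$ over the same steps.*

*Proof.* Fix $t$. Double every edge of a spanning tree of $G_t$, take an Euler circuit, and list the initial vertices of its edges in order. Consecutive terms of this list are adjacent in $G_t$. Each vertex $v$ occurs as many times as its degree in the tree, so at least once and at most $d_{\max}(v)$ times.

Repeat terms in place until each $v$ occurs exactly $|U_v|$ times. Then replace the occurrences of $v$ by the distinct elements of $U_v$. The resulting list defines a spanning path $P_t$ on $U$. The images under $\pi$ of adjacent vertices of $P_t$ are equal or adjacent in $G_t$. ∎

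## 3. The upper bound

### 3.1. Disjoint matchings in the reachability relation

A nonnegative square matrix is *doubly stochastic* if each row and each column sums to $1$.

**Lemma 6.** *Let $P$ be a temporal graph on a set $U$ of $N$ vertices whose snapshots are spanning paths. Let $g$ be an integer with $1\le g\le N/2$, and let $I$ be an interval of $8g$ steps. There is a doubly stochastic $U\times U$ matrix $M$, with entries in $\{0,1/g\}$, such that $M(x,y)>0$ only if $x$ can reach $y$ during $I$.*

*Proof.* All walks in this proof use only steps of $I$. Form a bipartite graph on two copies of $U$ by joining $x$ on the left to $y$ on the right whenever $x$ can reach $y$. It suffices to find $g$ edge-disjoint perfect matchings in this graph and average their permutation matrices.

Choose such matchings greedily. Suppose that after $r<g$ of them have been removed, no perfect matching remains. By Hall's theorem there are sets $A,B\subseteq U$ with $|A|+|B|>N$ such that no remaining edge joins $A$ on the left to $B$ on the right. Each vertex has lost exactly $r$ edges, so:

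> $(*)$ Each vertex of $A$ reaches at most $r$ vertices of $B$, and each vertex of $B$ is reached by at most $r$ vertices of $A$.

Put $C=A\cap B$ and $Z=U\setminus(A\cup B)$. Then
$$|C|-|Z|=|A|+|B|-N>0.$$

For $u\in C$ and $t\in I$, let $S(u,t)$ be the set of vertices $x$ such that $u$ reaches $x$ using only steps before $t$, and $x$ reaches $u$ using only steps after $t$. This set contains $u$. It is not all of $U$, since otherwise $(*)$ would give $|A|+|B|\le2r<N$.

As $P_t$ is connected, we can therefore choose an edge $xw$ of $P_t$ with $x\in S(u,t)$ and $w\notin S(u,t)$. We call $(u,t)$ a *record* with *tail* $x$ and *head* $w$. There are exactly $8g|C|$ records. They have two properties.

**(a)** If $(u,t)$ has head $w$, then $u$ reaches $w$ using steps $\le t$, and $w$ reaches $u$ using steps $\ge t$. Indeed, the chosen edge can be crossed in either direction at step $t$.

**(b)** For fixed $u$ and $w$, at most two records $(u,t)$ have head $w$. Indeed, suppose there were three, at times $t_1<t_2<t_3$. Applying (a) at $t_1$ and at $t_3$ gives $w\in S(u,t_2)$, which is impossible for the head of $(u,t_2)$.

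We now count the records according to their heads.

*Heads in $A\cup B$.* Fix $u\in C$. By (a) and $(*)$, the records $(u,t)$ have at most $r$ distinct heads in $B$ and at most $r$ distinct heads in $A$. By (b), at most $4r$ of them have their head in $A\cup B$. In total, at most $4r|C|$ records have their head in $A\cup B$.

*Heads in $Z$.* Suppose $w\in Z$ is a head. Choose a record $(u_0,t_0)$ with head $w$ and with $t_0$ as small as possible.

- If $(u,t)$ has head $w$ and $t>t_0$, then $u_0$ reaches $u$ via $w$, by (a). Since $u_0\in A$ and $u\in B$, there are at most $r$ such vertices $u$. By (b), there are at most $2r$ such records.
- If $(u,t_0)$ has head $w$, then its tail is one of the at most two neighbours of $w$ in $P_{t_0}$. If $(u,t_0)$ and $(u',t_0)$ have the same tail $x$, then $u$ reaches $u'$ via $x$. By $(*)$, each tail occurs in at most $r$ of these records. So there are at most $2r$ of them.

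Hence at most $4r|Z|$ records have their head in $Z$.

Adding the two counts gives
$$8g|C|\le4r|C|+4r|Z|\le8r|C|.$$
Since $|C|>0$, this contradicts $r<g$. ∎

### 3.2. Visiting many new vertices

Let $G$ and $d$ be as in Theorem 1, and put $k=\lceil\log_2(n/d)\rceil$. Then
$$k\ge1,\qquad n\le2^kd<2n. \tag{1}$$

**Lemma 7.** *For every $S\subseteq V$ and every interval of $8kn$ steps, some temporal walk during this interval visits at least $|S|/(4dk)$ vertices of $S$. Its starting vertex is not prescribed. Such a walk can be found in deterministic polynomial time.*

*Proof.* Apply Lemma 5 with $|U_v|=d_{\max}(v)+d$. The number $N=|U|$ satisfies
$$2n\le N\le2dn. \tag{2}$$
For each $v$, fix a subset $U'_v\subseteq U_v$ of size exactly $d$.

*A random walk.* For $1\le i<2^k$, let $2^{\nu(i)}$ be the largest power of two dividing $i$, and put
$$g_i=d\,2^{\nu(i)}.$$
By (1) and (2), $g_i\le d2^{k-1}<n\le N/2$. For each $j\in\{0,\dots,k-1\}$, exactly $2^{k-1-j}$ indices $i$ have $\nu(i)=j$. Therefore
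$$\sum_{i=1}^{2^k-1}8g_i=4k\,2^kd<8kn.$$
So the given interval contains consecutive disjoint intervals $I_1,\dots,I_{2^k-1}$ with $|I_i|=8g_i$. Let $M_i$ be the matrix given by Lemma 6 for $P$, $I_i$ and $g_i$.

Define a Markov chain $X_0,\dots,X_{2^k-1}$ on $U$ by choosing $X_0$ uniformly and using $M_i$ for the transition from $X_{i-1}$ to $X_i$. The matrices are doubly stochastic, so every $X_i$ is uniform on $U$. For every outcome of positive probability, some temporal walk in $P$ passes through all the $X_i$ in order. Its image in $G$ visits all the vertices $\pi(X_i)$.

*Transition probabilities.* Let $0\le a<b<2^k$. Let $j$ be the highest binary digit in which $a$ and $b$ differ, where digits are numbered from $0$. Setting the digits of $b$ below digit $j$ to zero gives an index $i$ with $a<i\le b$ and $\nu(i)=j$.

Write $M_{a+1}\cdots M_b=M'M_iM''$, where $M'$ and $M''$ are possibly empty products and are doubly stochastic. For all $x,y\in U$,
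$$
\Pr(X_b=y\mid X_a=x)
=\sum_{z,z'}M'(x,z)M_i(z,z')M''(z',y)
\le\frac1{g_i}\sum_zM'(x,z)\sum_{z'}M''(z',y)
=\frac1{d2^j}.
$$
It follows that, for every $v\in V$,
$$\Pr(X_a\in U'_v\text{ and }X_b\in U'_v)\le\frac dN\,2^{-j}. \tag{3}$$

*The second moment.* Let $Y_v$ be the number of indices $i$ with $X_i\in U'_v$. By (1) and (2),
$$\mu:=\mathbb E Y_v=\frac{2^kd}{N}\ge\frac1{2d}.$$
Exactly $2^{k-1+j}$ pairs $a<b$ have highest differing digit $j$. So (3) gives
$$\mathbb E Y_v^2\le\mu+2\sum_{j=0}^{k-1}2^{k-1+j}\cdot\frac dN\,2^{-j}=(k+1)\mu.$$

Consider the polynomial
$$\varphi(y)=\frac{2y}{k+1}-\frac{y^2}{(k+1)^2}=1-\Big(1-\frac y{k+1}\Big)^2.$$
It satisfies $\varphi(0)=0$ and $\varphi\le1$. Hence the walk visits at least $\Phi:=\sum_{v\in S}\varphi(Y_v)$ vertices of $S$. Moreover,
$$\mathbb E\Phi\ge|S|\Big(\frac{2\mu}{k+1}-\frac{\mu}{k+1}\Big)\ge\frac{|S|}{2d(k+1)}\ge\frac{|S|}{4dk}.$$
Some outcome therefore gives the required walk.

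*The algorithm.* The matrices $M_i$ are found by computing reachability and repeatedly removing perfect matchings. The variable $\Phi$ is a quadratic polynomial in the indicators of the events $X_i\in U'_v$. Its conditional expectation given $X_0,\dots,X_i$ can thus be computed exactly from products of the transition matrices, whose entries have polynomial bit length. Fix $X_0,X_1,\dots$ in turn, each time choosing a value of positive conditional probability that does not decrease this conditional expectation. The resulting outcome has $\Phi\ge|S|/(4dk)$. ∎

### 3.3. Proof of Theorem 1

Divide time into rounds of $9kn$ steps. In each round, apply Lemma 7 to the set of vertices not yet visited and to the last $8kn$ steps of the round. By Lemma 4, the first $n$ steps of the round suffice to reach the start of the resulting walk.

After $4dk^2$ rounds, the number of unvisited vertices is at most
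$$n\Big(1-\frac1{4dk}\Big)^{4dk^2}\le ne^{-k}\le n2^{-k}\le d.$$
Visit these vertices one at a time using Lemma 4. The total number of steps is at most
$$4dk^2\cdot9kn+dn\le37\,dnk^3.$$
Every part of the construction runs in deterministic polynomial time. ∎

## 4. The lower bound

We first analyse a game in which a hunter searches for a randomly moving rabbit. We then build a temporal graph in which at least half of the vertices behave as independent rabbits and every temporal walk behaves as a hunter.

### 4.1. A hierarchical hunting game

Fix integers $b\ge8$, $h\ge1600$ and $R\ge1$, and write $[b]=\{1,\dots,b\}$. Put
$$\tau_j=(j+1)b^j,\qquad \ell_j=4b^j,\qquad E=R\tau_h.$$

**Cells.** A *leaf* is a word $(x_0,\dots,x_{h-1})\in[b]^h$. For $0\le j\le h$, a *$j$-cell* is a maximal set of leaves that agree in coordinates $j,\dots,h-1$. The cells form a complete $b$-ary tree. The $0$-cells are the single leaves, and the unique $h$-cell is the root.

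**Blocks.** The game has $E$ *epochs*, numbered $1,\dots,E$. Divide them into $R$ intervals of length $\tau_h$, called *$h$-blocks*. For $j=h-1,\dots,0$ in turn, divide each $(j+1)$-block into consecutive *$j$-blocks* of length $\tau_j$, except that the last may be shorter. The $0$-blocks are the single epochs.

**The rabbit.** For every $j<h$ and every $j$-block, choose an independent uniform digit in $[b]$. In epoch $e$, the rabbit sits at the leaf whose coordinate $j$ is the digit of the $j$-block containing $e$. Since the blocks are nested, the rabbit stays in one $j$-cell throughout each $j$-block.

**Hunters.** A *hunter* is a partial function $H$ from epochs to leaves with the following property for each $j<h$.

> **(H)** If $e<e'$ lie in the same $j$-block, and $H(e),H(e')$ are defined and lie in different $j$-cells, then $e'-e>\ell_j$.

The hunter *catches* the rabbit if the rabbit sits at $H(e)$ in some epoch $e$.

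The parameters are chosen so that the hunter loses a fraction of order $1/j$ of its efficiency at level $j$. If it changes its $j$-cell often, it loses time to (H). If it stays in one $(j+1)$-cell for many $j$-blocks, its chances of success in these blocks overlap. The next lemma makes this precise.

**Lemma 8.** *Every fixed hunter fails to catch the rabbit with probability at least $\exp(-1600R/h)$.*

*Proof.* Fix a hunter $H$. Call a nonempty interval $J$ of epochs *$j$-admissible* if it lies in one $j$-block and all values of $H$ on $J$ lie in one $j$-cell. Let $p_j(J)$ be the probability that, in some epoch $e\in J$ where $H$ is defined, the rabbit agrees with $H(e)$ in coordinates $0,\dots,j-1$.

We claim that, for $0\le j\le h$ and every $j$-admissible $J$,
$$p_j(J)\le\alpha_j\Big(1+\frac{|J|}{\ell_j}\Big),\qquad\text{where }\alpha_j=\frac{1600}{(j+1)^2}. \tag{4}$$
For $j\le39$ this holds because $\alpha_j\ge1$. Suppose it holds for some $j$ with $39\le j<h$, and let $J$ be $(j+1)$-admissible. Write
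$$s=j+1\ge40,\qquad \alpha=\alpha_j=\frac{1600}{s^2},\qquad x=\frac{|J|}{\ell_{j+1}},\qquad p=p_{j+1}(J).$$
Since $\alpha_{j+1}=\alpha s^2/(s+1)^2\ge\alpha(1-2/s)$, it suffices to prove
$$p\le\alpha(1+x)(1-2/s). \tag{5}$$

Let $J_1,\dots,J_k$ be the nonempty intersections of $J$ with $j$-blocks, in order. Each has length at most $\tau_j$, and all except possibly the first and last have length exactly $\tau_j$. As $\tau_j/\ell_{j+1}=s/(4b)$, we have
$$\frac{(k-2)s}{4b}\le x\le\frac{ks}{4b}. \tag{6}$$

Let $\mathcal A_i$ be the event that the rabbit agrees with $H$ in coordinates $0,\dots,j$ in some epoch of $J_i$. Then $p=\Pr(\bigcup_i\mathcal A_i)$. The events $\mathcal A_i$ depend on disjoint sets of digits, so they are independent.

We next show that
$$\Pr(\mathcal A_i)\le y_i:=\frac\alpha b\Big(1+\frac{|J_i|}{\ell_j}\Big). \tag{7}$$
This is clear if $H$ is nowhere defined on $J_i$. Otherwise, list the epochs of $J_i$ where $H$ is defined, and split the list into maximal runs on which $H$ stays in one $j$-cell. Let $K_1,\dots,K_r$ be the intervals spanned by these runs. Each is $j$-admissible. By (H), at least $\ell_j$ epochs lie strictly between consecutive intervals, so
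$$\sum_{a=1}^r(|K_a|+\ell_j)\le|J_i|+\ell_j.$$
Within a run, coordinate $j$ is constant for both the hunter and the rabbit. The two values agree with probability $1/b$, independently of the rabbit's lower coordinates. The union bound and the induction hypothesis give
$$\Pr(\mathcal A_i)\le\frac1b\sum_{a=1}^rp_j(K_a)\le\frac\alpha b\sum_{a=1}^r\Big(1+\frac{|K_a|}{\ell_j}\Big)\le y_i.$$
This proves (7). Put
$$Y=\sum_{i=1}^ky_i=\alpha\Big(\frac kb+x\Big).$$

*Case 1: $k\le b/2$.* By (6), $x\le s/8$, and so $2(1+x)/s\le1/2$. Therefore
$$p\le Y\le\alpha(x+1/2)\le\alpha(1+x)(1-2/s),$$
which is (5).

*Case 2: $k>b/2$.* Now $k\ge5$, so (6) gives $x\ge ks/(8b)\ge s/16$. Hence
$$\frac{100}s\le\alpha x\le Y\le\alpha x\Big(1+\frac8s\Big). \tag{8}$$
Since $(1+8/s)(1-10/s)\le1-2/s$, inequality (5) will follow from
$$p\le Y(1-10/s). \tag{9}$$
If $Y\ge3/2$, the right side of (9) exceeds $1$ because $s\ge40$. So assume $Y<3/2$.

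At least three of the $J_i$ have the maximum length $\tau_j$, so every $y_i$ is at most $Y/3$. The shortest initial segment of $y_1,\dots,y_k$ with sum at least $Y/3$ therefore has sum $Y_1\in[Y/3,2Y/3]$. Put $Y_2=Y-Y_1$. Then $Y_1,Y_2<1$ and $Y_1Y_2\ge2Y^2/9$.

Apply the union bound within each of the two corresponding groups of events, and independence between the groups. This gives
$$p\le1-(1-Y_1)(1-Y_2)=Y-Y_1Y_2\le Y\Big(1-\frac{2Y}9\Big).$$
By (8), $2Y/9\ge10/s$. This proves (9) and completes the induction.

Every $h$-block is $h$-admissible. By (4), the probability of a catch in a given $h$-block is at most
$$\frac{1600}{(h+1)^2}\Big(1+\frac{h+1}4\Big)\le\frac{800}h\le\frac12.$$
Different $h$-blocks use disjoint sets of digits. The probability of no catch is therefore at least $(1-800/h)^R\ge\exp(-1600R/h)$. ∎

### 4.2. Proof of Theorem 2

Let $n$ be sufficiently large, and first suppose that $10\le\Delta\le n^{1/3200}$. Set
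$$b=\Delta-2,\qquad h=\Big\lfloor\frac{\ln n}{2\ln b}\Big\rfloor,\qquad R=\Big\lfloor\frac{h\ln n}{6400}\Big\rfloor,\qquad L=\Big\lfloor\frac n{40hb^{h-1}}\Big\rfloor.$$
Then $1600\le h\le\ln n$, $b^h\le\sqrt n$ and $R,L\ge1$. We use the game with parameters $b,h,R$. Epoch $e$ corresponds to the $L$ steps $(e-1)L+1,\dots,eL$.

**Vertices.** Give each cell its own set of vertices, called its *queue*. The queue of a leaf has one vertex. For $0\le j<h$, the queue of a $(j+1)$-cell has $10b^jL$ vertices. The total number of queue vertices is
$$b^h+\sum_{j=0}^{h-1}b^{h-j-1}\cdot10b^jL=b^h+10hb^{h-1}L\le\sqrt n+\frac n4\le\frac n2.$$
Add further vertices, called *rabbits*, until there are $n$ vertices. Give each rabbit an independent random trajectory as in Section 4.1. There are at least $n/2$ rabbits.

**Snapshots.** For $1\le t\le EL$, the snapshot $G_t$ has the following edges.

- A queue with vertices $z_0,\dots,z_{q-1}$ forms the path $z_t,z_{t+1},\dots,z_{t+q-1}$, with indices modulo $q$. We call $z_t$ its *front* at step $t$.
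- The front of the queue of each non-root cell is joined to the front of the queue of its parent.
- The rabbits sitting at a given leaf in the current epoch, if there are any, form a path. One end of this path is joined to the queue vertex of that leaf.

Each snapshot is a spanning tree of maximum degree at most $b+2=\Delta$. For $t>EL$, put $G_t=G_{EL}$.

**Crossing a queue is slow.** This is the rotating-cycle argument of [5]. Suppose a walk enters a queue of $q$ vertices at step $t$ and next leaves it at step $t'$.

The walk enters at $z_t$. So at the start of step $t+1$, its distance from the current front is $q-1$. While the walk stays in the queue, this distance decreases by at most two per step: one from its own move and one from the rotation. At the start of step $t'$ the distance must be zero. Thus $q-1\le2(t'-t-1)$, which gives
$$t'-t>q/2. \tag{10}$$

**Every walk gives a hunter.** Fix any trajectories for the rabbits and any temporal walk $W_0,\dots,W_{EL}$. Say that the walk is *at the leaf $x$ at step $t\ge1$* if $W_t$ is the queue vertex of $x$, or is a rabbit that sits at $x$ in the epoch containing $t$.

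Suppose the walk is at leaves $x$ and $x'$ at steps $t_1<t_2$ whose epochs lie in the same $j$-block. Suppose also that $x$ lies in a $j$-cell $C$ and that $x'\notin C$.

Let $V_C$ consist of the queues of $C$ and of its descendants, together with the rabbits sitting in $C$. This set does not change during the block. In each snapshot of the block, the only edge leaving $V_C$ leads to the queue of the parent of $C$. We have $W_{t_1}\in V_C$, while $W_{t_2}$ lies neither in $V_C$ nor in that queue. So the walk enters and leaves that queue during steps $t_1+1,\dots,t_2$. By (10),
$$t_2-t_1>5b^jL\ge(\ell_j+1)L. \tag{11}$$

For $j=0$, inequality (11) shows that the walk is at no more than one leaf in each epoch $e$. Let $H(e)$ be this leaf, when it exists. For general $j$, inequality (11) shows that $H$ satisfies (H). Thus $H$ is a hunter.

Every rabbit among $W_1,\dots,W_{EL}$ is caught by $H$. If $W_0$ is a rabbit, then at step $1$ the walk is at the leaf where that rabbit sits, so this rabbit is caught as well. An exploration within $EL$ steps therefore gives a hunter that catches every rabbit.

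**No hunter catches every rabbit.** The set of all hunters does not depend on the trajectories. Since $E=R(h+1)b^h=O(\sqrt n\log^3n)$, the number of hunters is at most
$$(b^h+1)^E=\exp\big(O(\sqrt n\log^4n)\big).$$
By Lemma 8, a fixed hunter misses each rabbit with probability at least $\exp(-1600R/h)\ge n^{-1/4}$. The rabbits are independent, so it catches them all with probability at most
$$(1-n^{-1/4})^{n/2}\le\exp(-n^{3/4}/2).$$
For large $n$, the union bound shows that there are trajectories for which no hunter catches every rabbit. In the resulting temporal graph, every exploration takes more than
$$EL=R(h+1)b^hL\ge\frac{Rbn}{80}=\Omega\Big(\Delta n\,\frac{\log^2n}{\log\Delta}\Big)$$
steps. All implied constants are absolute.

**Small degrees.** Finally, let $2\le\Delta<10$. Take the temporal graph just constructed, with degree bound $10$ and $\lfloor n/30\rfloor$ vertices. Apply Lemma 5 with sets $U_v$ of size at least $30$ and total size $n$. The snapshots of the resulting temporal graph $P$ are paths. Every exploration of $P$ projects to an exploration of the original temporal graph, so it takes $\Omega(n\log^2n)$ steps. ∎

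## 5. Proof of Corollary 3

Part 1 follows directly from Theorems 1 and 2.

For parts 2 and 3, apply Theorem 1 with $d=\lceil D\rceil\le2D$. Part 2 follows from $D\le2m/n$ and the standard bounds on the number of edges in the listed classes. Part 3 follows because $x\lceil\log_2(1/x)\rceil^3\to0$ as $x\to0$.

For the upper bound in part 4, we use the observation from [7] that the square of a connected graph has a spanning tree of maximum degree at most three. To obtain one, root a spanning tree, order the children of each vertex, and join each vertex to its first child and to its next sibling. Do this in every snapshot and apply Theorem 1. Each step of the resulting exploration takes at most two moves in the original snapshot.

For the lower bound in part 4, use the temporal graph $P$ from the end of Section 4.2. There $|U_v|\ge3d_{\max}(v)$, so in the proof of Lemma 5 we may expand every term of the list into a run of at least three terms. A step of at most two moves then starts and ends in the same run or in adjacent runs. Hence the positions between steps project to an ordinary temporal walk.

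A step that moves onto an interior vertex of a run must end in that run, and every $U_v$ contains such an interior vertex. So an exploration of $P$ with two moves per step projects to an ordinary exploration of the original temporal graph. It therefore takes $\Omega(n\log^2n)$ steps. ∎

## 6. What remains open

For snapshots of bounded degree, one factor of $\log n$ separates Theorems 1 and 2, and we do not know which bound is closer to the truth.

The construction for Theorem 2 does not keep the underlying graph sparse. When the underlying graph itself is planar or has bounded degree, the worst-case exploration time lies between the lower bound $\Omega(n\log n)$ of [6] and our upper bound $O(n\log^3n)$.
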